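\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\obstacle}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Local decay without logarithmic loss]{Local decay of $C_0$-semigroups without logarithmic loss and resonance expansions for arbitrary obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

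\begin{abstract}
We prove a Tauberian theorem for truncated $C_0$-semigroups on Hilbert spaces, under a quadratic identity for the truncated resolvent, together with a converse. For waves outside an arbitrary obstacle, in any dimension $d\geq2$, it shows that the truncated resolvent determines the rate of local energy decay without the logarithmic loss of Popov--Vodev and Batty--Duyckaerts. For general truncated unitary groups the loss is shown to be necessary. We also remove the assumption of a resonance-free strip from the decay theorem of Bony--Petkov and Stahn. Outside every smooth obstacle, a wave with $m$ additional derivatives is locally the sum of a low-frequency tail, finitely many resonant modes and a remainder $O(t^{-m/(d-1)})$. Nothing is assumed about trapped rays or about the separation of resonances.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $A$ generate a bounded $C_0$-semigroup $T$, and suppose that the resolvent of $A$ grows like $|s|^\alpha$ along the imaginary axis. Batty and Duyckaerts \cite{BaDu} proved that $\norm{T(t)A^{-m}}=O((\log t/t)^{m/\alpha})$. Borichev and Tomilov \cite{BoTo} showed that the logarithm is needed on Banach spaces and can be dropped on Hilbert spaces, where resolvent growth and decay are therefore equivalent. Rozendaal, Seifert and Stahn \cite{RSS} extended this to all growth bounds of positive increase. See \cite{CST} for a survey.

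In scattering theory the group is unitary, and only a truncation $\chi T(t)\chi$ can decay. Truncation destroys the semigroup law on which the Hilbert space results rest. Accordingly, the local Tauberian theorems of Popov and Vodev \cite{PoVo}, of \cite{BaDu,BBT}, and of Stahn \cite{St} all carry the logarithm, as does the general scalar theorem of Debruyne \cite{De}. For arbitrary functions it cannot be removed \cite{BoTo,St,DeSe}. Stahn avoided it for waves in one situation, namely when a strip next to the imaginary axis contains no resonances. Combined with an estimate of Bony and Petkov \cite{BoPe}, his theorem then gives the rate $t^{-m/(d-1)}$, apart from the contribution of zero frequency.

Two questions arise. Does the truncated resolvent determine the decay rate of waves exactly? And what replaces the Bony--Petkov--Stahn theorem when the strip does contain resonances? We answer both.

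By an \emph{obstacle} we mean a compact set $\obstacle\subset\R^d$, $d\geq2$, with non-empty interior and connected complement $\Omega$. Let $U(t)=e^{t\A}$ be the Dirichlet wave group on the energy space of $\Omega$. Let $\chi\in C_c^\infty(\R^d)$ be equal to $1$ near a ball containing $\obstacle$. For $m\in\N_1$ put
\begin{align*}
 G(z)=\chi(z-\A)\inv\chi,\qquad f(t)=\chi U(t)(1-\A)^{-m}\chi .
\end{align*}
The norm of $f(t)$ controls the local energy of waves whose data are compactly supported and have $m$ additional derivatives. The function $G$ continues meromorphically from the right half-plane to $\{|\Im z|>1/2\}$, and its poles are the \emph{resonances}. The low frequencies contribute a term $f_0(t)$, the contour integral (\ref{eq:f0}) around $i[-1,1]$. It decays exponentially for smooth obstacles in odd dimensions. In even dimensions it is the tail produced by the singularity of $G$ at zero.

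\begin{thm}\label{thm:intro_rate}
For every obstacle and every $m\in\N_1$ the following hold.
\begin{itemize}
\item[(i)] Let $\alpha>0$. Then $\norm{f(t)-f_0(t)}=O(t^{-m/\alpha})$ as $t\to\infty$ if and only if $\norm{G(is)}=O(|s|^\alpha)$ as $|s|\to\infty$.
\item[(ii)] If $M(s)=\sup_{1\leq|r|\leq s}\norm{G(ir)}$ has positive increase, then
\begin{align*}
 \sup_{\tau\geq t}\norm{f(\tau)-f_0(\tau)}\asymp M\inv(t)^{-m},\quad t\to\infty.
\end{align*}
\item[(iii)] Let $\delta>0$. Then $\norm{f(t)}=O(e^{-\delta't})$ for all $\delta'<\delta$ if and only if $G$ is analytic in $\{\Re z>-\delta\}$ and $\norm{G(z)}=O(1+|z|^m)$ in $\{\Re z\geq-\delta'\}$ for all $\delta'<\delta$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:intro_exp}
Let $\obstacle$ be any obstacle with smooth boundary, and let $\delta>0$ and $m\in\N_1$. There are a constant $C$, numbers $R_k\in[k,k+1)$, and a set $\Lambda$ of resonances in $\{\Re z>-2\delta,\ |\Im z|>1\}$, containing all those in $\{\Re z\geq-\delta,\ |\Im z|>1\}$, such that
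\begin{align}\label{eq:intro_exp}
 \Big\|f(t)-f_0(t)-\sum_{p\in\Lambda,\ |\Im p|<R_k}\ \Res_{z=p}\frac{e^{zt}G(z)}{(1-z)^m}\Big\|\leq\frac{C}{k^m}
\end{align}
for all large $k$ and all $t\geq Ck^{d-1}$. Without any regularity of the boundary the same is true for $t\geq Ck^d$.
\end{thm}

For $k\asymp t^{1/(d-1)}$ the remainder is $O(t^{-m/(d-1)})$. If some strip is free of resonances, then $\Lambda$ is empty for small $\delta$ and we recover the Bony--Petkov--Stahn rate. In general, (\ref{eq:intro_exp}) says that resonances describe all frequencies up to $k$ from time $Ck^{d-1}$ on. This is the Heisenberg time, the reciprocal of the mean spacing of the frequencies of a bounded domain.

Resonance expansions are classical for non-trapping obstacles \cite{LaPh}. With trapping, Tang and Zworski \cite{TaZw00} obtained them under a separation condition on the resonances, and Stefanov \cite{Ste} under the assumption of a polynomial resonance-free region. The closest result is due to Burq and Zworski \cite{BuZw}, see also \cite[Chapter 7]{DyZw}. It needs no such assumption, but holds for $t\geq k^L$ with a large exponent $L$, and so has a remainder of order $t^{-\ep m}$ for some small $\ep$. Concerning Theorem \ref{thm:intro_rate}, in odd dimensions one could also approach the upper bounds by applying global Hilbert space results to the Lax--Phillips semigroup. That route is not available in even dimensions.

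Both theorems follow from abstract results in which the semigroup law is replaced by a quadratic identity for $G$. For waves this identity is due to Vodev \cite{Vo}. We combine it with Plancherel's theorem on a reflected line, an idea used for untruncated semigroups by Helffer and Sj\"ostrand \cite{HeSj}. The proof of Theorem \ref{thm:intro_exp} refines the maximum principle argument of \cite{TaZw98,BoPe}. We factor out the poles by a Blaschke product and use the Hardy--Littlewood maximal inequality to find lines along which the contour can cross the resonances. Related polynomial bounds appear in \cite{DaSi} for matrices and in \cite{LSW} for most real frequencies.

Section \ref{sec:main} contains the two abstract theorems and Section \ref{sec:rates} their consequences for decay rates. In Section \ref{sec:opt} we prove the converse and show that the logarithmic loss does occur for general truncated unitary groups. We also show there that the exponent in the abstract expansion theorem is optimal. We do not know whether an actual obstacle requires the time $k^{d-1}$ in Theorem \ref{thm:intro_exp}. The wave equation is treated in Section \ref{sec:waves}.

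\textbf{Notation:} We write $\N_1=\{1,2,\ldots\}$, $\C_+=\{\Re z>0\}$ and $\Sigma=\{|\Im z|>1/2\}$. The constant $C$ may change from line to line. Integrals of operators are understood weakly. A non-decreasing function $M:[1,\infty)\to(0,\infty)$ has \emph{positive increase} if $M(R)\geq c(R/s)^aM(s)$ for some $a,c>0$ and all $R\geq s\geq1$. We put $M\inv(t)=\sup\{s;\ M(s)\leq t\}$ and
\begin{align*}
 \Omega_M=\{z;\ -1/M(|\Im z|)\leq\Re z\leq0,\ |\Im z|\geq1\}.
\end{align*}
A function on $\C_+$ is called analytic on a set $S$ if it extends analytically to a neighbourhood of $\C_+\cup S$.

\section{The main results}\label{sec:main}

Let $T$ be a bounded $C_0$-semigroup with generator $A$ on a complex Hilbert space $X$, let $\chi$ be a bounded operator on $X$, and fix $m\in\N_1$. We put
\begin{align*}
 G(z)=\chi(z-A)\inv\chi,\qquad f(t)=\chi T(t)(1-A)^{-m}\chi,\qquad\phi(z)=(1-z)^{-m}.
\end{align*}
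If $\delta_0>0$ and $G$ is analytic on the segments $[-\delta_0,0]\pm i$, we define
\begin{align}\label{eq:f0}
 f_0(t)=\frac1{2\pi i}\int_{\Gamma_0}e^{zt}\phi(z)G(z)\,dz ,
\end{align}
where $\Gamma_0$ is the polygon through $-\delta_0-i$, $\frac12-i$, $\frac12+i$, $-\delta_0+i$. Changing $\delta_0$ changes $f_0$ by an exponentially decaying function. If $G$ is analytic on $i[-1,1]$, then $f_0$ itself decays exponentially. We make no assumption on the singularities of $G$ in $i(-1,1)$.

We use two hypotheses. The first says that the evolution is free outside the region seen by $\chi$. The second is a bound of Weyl type.

\begin{itemize}
\item[(F)] There are a Hilbert space $X_0$, an analytic function $G_0:\Sigma\to\mathcal L(X_0)$, and bounded operators $Q:X\to X$, $J,W:X_0\to X$ and $J',W':X\to X_0$ such that, for $z,w\in\Sigma\cap\C_+$,
\begin{align}\label{eq:identity}
\begin{split}
 G(z)-G(w)&=(w-z)G(z)QG(w)\\
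 &\quad+(J+G(z)W)(G_0(z)-G_0(w))(J'-W'G(w)).
\end{split}
\end{align}
For each $a>0$ the derivative $G_0'$ is bounded on $\Sigma\cap\{|\Re z|\leq a\}$, and
\begin{align}\label{eq:G0}
 \int_{|s|>1/2}\norm{G_0'(\xi+is)x}^2+\norm{G_0'(\xi+is)^*y}^2+|\ip{G_0'(\xi+is)x}{y}|\,ds\leq C_a
\end{align}
for $|\xi|\leq a$ and all unit vectors $x,y$.
\item[(W)] There is $\nu>0$ such that for all $a,\ep>0$ there is $C$ with the following property. If $|s|\geq1$ and $|\xi|\leq a$, then each of $G(1+is)$ and $G_0(\xi+is)$ lies within distance $\ep$ of an operator of rank at most $C|s|^\nu$.
\end{itemize}

For $\chi=1$, hypothesis (F) holds with $Q=1$ and $X_0=\{0\}$, and (\ref{eq:identity}) is the resolvent identity. Note that (\ref{eq:identity}) persists under analytic continuation.

\begin{thm}\label{thm:main}
Assume (F). Let $M,K:[1,\infty)\to(0,\infty)$ be continuous and non-decreasing with $K\geq M$. Suppose that $G$ is analytic on $\Omega_M$ and that $\norm{G(z)}\leq K(|\Im z|)$ there. Define $f_0$ with $\delta_0=1/M(1)$. Then for every $c\in(0,1)$ there is $C$ such that
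\begin{align}\label{eq:main}
 \norm{f(t)-f_0(t)}\leq C\sup_{s\geq1}\ s^{-m}\min\Big\{1,\frac{K(s)}{M(s)}e^{-ct/M(s)}\Big\},\quad t\geq2.
\end{align}
\end{thm}

Thus the frequency $s$ starts to decay at time $M(s)\log(K(s)/M(s))$. In \cite{St} the corresponding time is at least $M(s)\log(sK(s))$. Here are three examples.
\begin{itemize}
\item[(a)] For $M\asymp K\asymp s^\alpha$ the rate is $t^{-m/\alpha}$, in place of $(\log t/t)^{m/\alpha}$.
\item[(b)] For $M=1/\delta$ and $K\asymp s^\alpha$ the rate is $\exp(-c\delta t\min\{1,m/\alpha\})$. The exponent in \cite[Section 5]{St} has $\alpha+1$ in place of $\alpha$.
\item[(c)] For $M=1/\delta$ and $K\asymp\exp(s^\alpha)$ the rate is $t^{-m/\alpha}$, as in \cite{St}.
\end{itemize}

\begin{thm}\label{thm:expansion}
Assume (F) and (W). Then $G$ is meromorphic on $\Sigma$. Suppose that it has no poles $is$ with $s$ real and $|s|\geq1$. Then for every $\delta>0$ there are $C$, $R_k$ and $\Lambda$ as in Theorem \ref{thm:intro_exp} such that (\ref{eq:intro_exp}) holds for all large $k$ and all $t\geq Ck^\nu$.
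\end{thm}

We begin with facts needed in both proofs. Let $\gamma>0$ and let $x,y$ be unit vectors. We have $\norm{G(\gamma+is)}\leq C/\gamma$. Plancherel's theorem for $T$ and $T^*$, together with $G'(z)=-\chi(z-A)^{-2}\chi$, gives
\begin{align}\label{eq:plancherel}
 \int_\R\norm{G(\gamma+is)x}^2+\norm{G(\gamma+is)^*y}^2+|\ip{G'(\gamma+is)x}{y}|\,ds\leq\frac C\gamma .
\end{align}
For $\Re z<1$ the function $\phi$ is the two-sided Laplace transform of the kernel $(-t)^{m-1}e^t/(m-1)!$ supported on $t<0$. The convolution of this kernel with $\chi T(\cdot)\chi$ equals $f$ on $[0,\infty)$. By (\ref{eq:plancherel}), Fourier inversion applies and gives
\begin{align}\label{eq:inversion}
 f(t)=\frac1{2\pi i}\int_{\Re z=1/t}e^{zt}\phi(z)G(z)\,dz,\quad t\geq2.
\end{align}

\begin{lem}\label{lem:osc}
Let $\gamma,t>0$, $\xi\leq1/2$ and $R\geq0$. For every interval $I\subset\{|s|\geq R\}$,
\begin{align*}
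 \Big\|\int_Ie^{ist}\phi(\xi+is)G(\gamma+is)\,ds\Big\|\leq\frac{C}{(1+R)^m\gamma t}.
\end{align*}
For bounded $I$ this also holds with $m=0$.
\end{lem}

\begin{proof}
Integrate by parts once. For the boundary terms and the term with $\phi'$, use $\norm{G(\gamma+is)}\leq C/\gamma$. For the term with $G'$, use (\ref{eq:plancherel}).
\end{proof}

Move the vertical side of $\Gamma_0$ to $\Re z=1/t$ and apply the lemma with exponents $0,\ldots,m$. This shows that $f_0$ and its derivatives up to order $m$ are bounded on $[0,\infty)$.

For fixed $w$ we rewrite (\ref{eq:identity}) as
\begin{align}\label{eq:solve}
 G(z)(1-L(z))=G(w)+J(G_0(z)-G_0(w))Y,
\end{align}
where $Y=J'-W'G(w)$ and $L(z)=(w-z)QG(w)+W(G_0(z)-G_0(w))Y$.

\begin{lem}\label{lem:continue}
Assume (F). There are $c_0\in(0,1/4)$ and $C$ with the following property. If $0\leq\Re w\leq1$, $|\Im w|\geq1$ and $G$ is analytic at $w$, then $G$ is analytic and bounded by $C(1+\norm{G(w)})$ on the disc $|z-w|\leq c_0/(1+\norm{G(w)})$.
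\end{lem}

\begin{proof}
For $|z-w|\leq1/4$ we have $\norm{L(z)}\leq C|z-w|(1+\norm{G(w)})$. The right-hand side of (\ref{eq:solve}) is bounded there by $C(1+\norm{G(w)})$. Invert $1-L(z)$ by a Neumann series.
\end{proof}

The next estimate removes the logarithm. Its right-hand side does not depend on the length of $I$.

\begin{lem}\label{lem:L1}
Assume (F) and let $0<\gamma\leq a$. Let $I\subset\{|s|\geq1\}$ be an interval. Suppose that $G$ is analytic on $[-\gamma,0]+iI$ and that $\norm{G(-\gamma+is)}\leq K$ for $s\in I$. Then, for unit vectors $x,y$,
\begin{align*}
 \int_I|\ip{(G(-\gamma+is)-G(\gamma+is))x}{y}|\,ds\leq C_a(1+\gamma K).
\end{align*}
\end{lem}

\begin{proof}
Put $z=-\gamma+is$ and $w=\gamma+is$, and write $G_0(z)-G_0(w)=2\gamma D$. Then $D$ is an average of $-G_0'$. So it is bounded and satisfies (\ref{eq:G0}) in place of $G_0'$. By (\ref{eq:identity}),
\begin{align}\label{eq:three}
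 G(z)-G(w)=2\gamma\big(JDJ'-JDW'G(w)+G(z)Z\big),
\end{align}
where $Z=QG(w)+WD(J'-W'G(w))$. By (\ref{eq:G0}) and (\ref{eq:plancherel}), the norm of $Zx$ in $L^2(I;X)$ is at most $C\gamma^{-1/2}$. Exchanging $z$ and $w$ in (\ref{eq:identity}) gives
\begin{align*}
 G(z)=G(w)+2\gamma\big(G(w)QG(z)+(J+G(w)W)D(J'-W'G(z))\big).
\end{align*}
Taking adjoints, we find
\begin{align*}
 \norm{G(z)^*y}\leq C(1+\gamma K)\big(\norm{G(w)^*y}+\norm{D^*J^*y}\big).
\end{align*}
Hence the norm of $G(z)^*y$ in $L^2(I;X)$ is at most $C(1+\gamma K)\gamma^{-1/2}$. By (\ref{eq:G0}) and the Cauchy--Schwarz inequality, the three terms in (\ref{eq:three}) contribute at most $C\gamma$, $C\gamma^{1/2}$ and $C(1+\gamma K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $t\geq2$ and let $\rho>0$ be the supremum in (\ref{eq:main}). Let $n$ be the largest integer with $2^{-nm}\geq e\rho$. Since $f$ and $f_0$ are bounded, we may assume that $n$ exceeds any fixed $n_0$. Put $\gamma_k=1/M(2^k)$ and $\kappa_k=\gamma_kK(2^k)\geq1$. By the definition of $\rho$,
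\begin{align}\label{eq:kappa}
 \kappa_ke^{-ct\gamma_k}\leq2^{km}\rho\leq e\inv,\quad 0\leq k\leq n.
\end{align}
In particular $t\gamma_k\geq1$ for these $k$.

Let $R=3\cdot2^{n-2}$. We deform the line in (\ref{eq:inversion}) into $\Gamma_0$, the following path, and its mirror image in the real axis. For $k=1,\ldots,n$ go horizontally from $-\gamma_{k-1}+2^{k-1}i$ to $-\gamma_k+2^{k-1}i$, and then vertically to height $\min\{2^k,R\}$. From $-\gamma_n+iR$ cross to $1/t+iR$, and continue vertically to infinity. The mirror image is estimated in the same way, so we ignore it.

\textit{The steps.} On the $k$-th vertical segment write
\begin{align*}
 G(-\gamma_k+is)=\big(G(-\gamma_k+is)-G(\gamma_k+is)\big)+G(\gamma_k+is).
\end{align*}
By Lemmas \ref{lem:L1} and \ref{lem:osc}, this segment contributes at most $C2^{-km}\kappa_ke^{-t\gamma_k}$. The $k$-th horizontal segment contributes at most $C2^{-km}K(2^k)t\inv e^{-t\gamma_k}$. Since $t\gamma_k\geq1$, this obeys the same bound. Using (\ref{eq:kappa}) twice and summing a geometric series, we get
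\begin{align*}
 \sum_{k=1}^n2^{-km}\kappa_ke^{-t\gamma_k}\leq\rho\sum_{k=1}^ne^{-(1-c)t\gamma_k}\leq\rho\sum_{k=1}^n(2^{km}\rho)^{(1-c)/c}\leq C\rho.
\end{align*}

\textit{The crossing.} Consider the rectangle $-\gamma_n\leq\Re z\leq1/t$, $|\Im z-R|\leq2^{n-2}$. Its width $\ell=\gamma_n+1/t$ is bounded independently of $t$. Lemma \ref{lem:continue} and the bound $\norm{G(z)}\leq C/\Re z$ show that $\norm G\leq CK(2^n)\leq Ct\kappa_n$ throughout the rectangle. On its right side $\norm G\leq Ct$.

Put $u=(1/t-\xi)/\ell$. At the point $\xi+iR$ the left side has harmonic measure at most $u$. By separation of variables, the top and bottom together have harmonic measure
\begin{align*}
 \frac4\pi\sum_{j\text{ odd}}\frac{\sin(j\pi u)}{j\cosh(j\pi2^{n-2}/\ell)}\leq\ep_nu ,
\end{align*}
where $\ep_n\to0$. Choose $n_0$ so that $c(1+\ep_n)\leq c':=(1+c)/2$ for $n\geq n_0$. The function $\log\norm G$ is subharmonic, and $\log\kappa_n\leq ct\ell$ by (\ref{eq:kappa}). Hence
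\begin{align*}
 \norm{G(\xi+iR)}\leq Ct\kappa_n^{(1+\ep_n)u}\leq Cte^{-c't\xi}.
\end{align*}
So the crossing contributes at most $CR^{-m}\int_{-\infty}^{1/t}te^{(1-c')t\xi}\,d\xi\leq CR^{-m}$.

\textit{The half-line.} By Lemma \ref{lem:osc} with $\gamma=\xi=1/t$, it contributes at most $CR^{-m}$.

Finally, $R^{-m}\leq C\rho$ by the maximality of $n$.
\end{proof}

For Theorem \ref{thm:expansion} we need contours which pass between the poles.

\begin{lem}\label{lem:lines}
Assume (F) and (W). Then $G$ is meromorphic on $\Sigma$. Given $\delta>0$, there is $C$ such that the following hold for all real $s_0$ of large modulus, with $N=|s_0|^\nu$.
\begin{itemize}
\item[(i)] There is $\gamma\in(\delta,2\delta)$ with $\norm{G(-\gamma+is)}\leq e^{CN}$ for $|s-s_0|\leq2$.
\item[(ii)] For all $s\in[s_0-1,s_0+1]$ outside a set of measure at most $1/4$,
\begin{align*}
 \norm{G(\xi+is)}\leq CNe^{CN|\xi|},\quad-2\delta\leq\xi\leq1/N.
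\end{align*}
\item[(iii)] If $0<\sigma\leq1$ and $G$ has no pole within distance $\sigma$ of $is_0$, then $\norm{G(is_0)}\leq CN/\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
By (W) and analyticity, $G_0$ has compact values. So for $w=1\pm i$ the function $L$ in (\ref{eq:solve}) is analytic and compact-valued on the component of $\Sigma$ containing $w$, and $L(w)=0$. The analytic Fredholm theorem shows that $G$ is meromorphic.

\textit{Step 1: a determinant.} Let $a=2\delta+5$ and $w=1+is_0$, and let $D_r$ be the closed disc of radius $r$ about $w$. On $D_{8a}$ the function $L$ and the right-hand side of (\ref{eq:solve}) are bounded, and $G_0$ is Lipschitz, uniformly in $s_0$. Apply (W) to $G(w)$ and to $G_0$ at the points of a sufficiently fine finite net in $D_{8a}$. This gives an orthogonal projection $\Pi$ of rank at most $CN$ such that $L_1=(1-\Pi)L$ has norm at most $1/2$ on $D_{8a}$.

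With $L_2=\Pi L(1-L_1)\inv$ we have $1-L=(1-L_2)(1-L_1)$. Let $h(z)$ be the determinant of $1-L_2(z)$ on the range of $\Pi$. Then $h(w)=1$ and $|h|\leq e^{CN}$. By Cramer's rule and (\ref{eq:solve}), $hG$ is analytic and $\norm{hG}\leq e^{CN}$ on $D_{8a}$.

Let $b$ be the monic polynomial with the same zeros as $h$ in $D_{4a}$. By Jensen's formula, $\deg b\leq CN$. The maximum principle on $D_{6a}$ gives $|h/b|\leq e^{CN}$ there, while $|h(w)/b(w)|\geq e^{-CN}$. Since $h/b$ has no zeros in $D_{4a}$, Harnack's inequality gives $|h/b|\geq e^{-CN}$ on $D_{3a}$. Therefore
\begin{align}\label{eq:bG}
 \norm{b(z)G(z)}\leq e^{CN},\quad z\in D_{3a}.
\end{align}

Given at most $CN$ real numbers $r_j$, every interval of fixed length contains a point $r$ with $\prod_j|r-r_j|\geq e^{-CN}$. Indeed, the mean of $\log|r-r_j|$ over the interval is bounded below. Taking for $-r_j$ the real parts of the zeros of $b$, we obtain (i) from (\ref{eq:bG}).

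\textit{Step 2: a Blaschke product.} Let $\eta\in(0,1]$ and $z_0=\eta+is_0$. Taking for $r_j$ the distances from $z_0$ to the zeros of $b$, we find $r\in[a,2a]$ such that $\norm G\leq e^{CN}$ on the circle $|z-z_0|=r$. Let $p_1,\ldots,p_n$ be the poles of $G$ in $D_{3a}$, repeated according to their order. Then $n\leq CN$ and $\Re p_j\leq0$. Put
\begin{align*}
 B(z)=\prod_{j=1}^n\frac{z-p_j}{z+\overline{p_j}-2\eta}.
\end{align*}
We have $|B|\leq1$ for $\Re z\leq\eta$. So $BG$ is analytic on the left half of the disc $|z-z_0|\leq r$. It is bounded by $C/\eta$ on the diameter and by $e^{CN}$ on the arc. For $|z-z_0|\leq r-1$ the arc has harmonic measure at most $C(\eta-\Re z)$. Hence
\begin{align}\label{eq:BG}
 \norm{G(z)}\leq\frac{C}{\eta}\,\frac{e^{CN(\eta-\Re z)}}{|B(z)|},\quad-2\delta\leq\Re z\leq\eta,\ |\Im z-s_0|\leq1.
\end{align}
To prove (iii), take $\eta=\sigma/N$ and $z=is_0$. Each factor of $1/B(z)$ then has modulus at most $1+2/N$, so $1/|B(z)|\leq C$.

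\textit{Step 3: proof of (ii).} Take $\eta=1/N$ and $z=\xi+is$. Write $y=\eta-\xi\geq0$, $y_j=\eta-\Re p_j>0$ and $u_j=s-\Im p_j$. Treating the cases $y_j\leq2y$ and $y_j>2y$ separately, we obtain
\begin{align*}
 \log\frac1{|B(z)|^2}&=\sum_j\log\Big(1+\frac{4yy_j}{u_j^2+(y-y_j)^2}\Big)\\
 &\leq\sum_j\log\Big(1+\frac{8y^2}{u_j^2}\Big)+16y\sum_j\frac{y_j}{u_j^2+y_j^2}.
\end{align*}
As a function of $s$, the last sum has integral $\pi n$. By Chebyshev's inequality it is at most $CN$ outside a set of measure $1/8$. Next, apply the weak type Hardy--Littlewood inequality to the measure with unit masses at the points $\Im p_j$. Outside another set of measure $1/8$ it gives
\begin{align*}
 \#\{j;\ |u_j|\leq v\}\leq CNv\quad\text{for all }v>0.
\end{align*}
For such $s$ the first sum is at most $CN\int_0^\infty\log(1+8y^2/v^2)\,dv\leq CNy$.

Neither exceptional set depends on $y$. Outside them $1/|B(z)|\leq e^{CNy}$. Since $Ny\leq1+N|\xi|$, assertion (ii) follows from (\ref{eq:BG}).
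\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
Let $k_0$ be so large that Lemma \ref{lem:lines} applies for $|s_0|\geq k_0$. For $k\geq k_0$ choose $R_k\in[k,k+1)$ such that part (ii) holds both for $(s_0,s)=(k,R_k)$ and for $(s_0,s)=(-k,-R_k)$. Let $\gamma_k$ be given by part (i) for $s_0=k$.

Let $\Gamma$ be the staircase which runs vertically from $-\gamma_k+iR_k$ to $-\gamma_k+iR_{k+1}$ and then horizontally to $-\gamma_{k+1}+iR_{k+1}$, for all $k\geq k_0$. Construct a staircase in the lower half-plane in the same way. Let $\Lambda$ consist of the poles with $|\Im z|>R_{k_0}$ to the right of these staircases, and of the finitely many poles with $1<|\Im z|\leq R_{k_0}$ and $\Re z\geq-\delta$. The latter have negative real parts. So their residues are $O(e^{-\delta_1t})$ for some $\delta_1>0$.

Let $k>k_0$ and $t\geq C_1k^\nu$, where $C_1\geq2$ is large. We deform the line in (\ref{eq:inversion}) into $\Gamma_0$ and two further paths. We describe the upper one, which has four parts.

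The first part is a fixed path from $-\delta_0+i$ to the starting point of $\Gamma$. It runs close to the imaginary axis, within $\{\Re z<0\}$, up to height $R_{k_0}$ and then horizontally, and it passes to the right of all poles below that height. After decreasing $\delta_1$, it contributes $O(e^{-\delta_1t})$.

The second part follows $\Gamma$ up to height $R_k$. It has length $O(k)$, and on it $\Re z\leq-\delta$ and $\norm G\leq e^{Ck^\nu}$. For large $C_1$ it contributes at most $Cke^{-\delta t/2}$.

The third part crosses horizontally to $1/t+iR_k$. By Lemma \ref{lem:lines}(ii), for large $C_1$ it contributes at most
\begin{align*}
 Ck^{-m}\int_{-2\delta}^{1/t}k^\nu e^{Ck^\nu|\xi|+t\xi}\,d\xi\leq Ck^{-m}\frac{k^\nu}t.
\end{align*}

The last part is the half-line above $1/t+iR_k$. It contributes at most $Ck^{-m}$ by Lemma \ref{lem:osc}.

Since $t\geq C_1k^\nu$, all these terms are $O(k^{-m})$. The poles crossed in the deformation are the points of $\Lambda$ with $R_{k_0}<|\Im p|<R_k$. The residue theorem now gives (\ref{eq:intro_exp}).
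\end{proof}

\section{Decay rates for truncated $C_0$-semigroups}\label{sec:rates}

We keep the setting of Section \ref{sec:main} and assume (F). The first corollary requires information only on the imaginary axis.

\begin{cor}\label{cor:axis}
Let $M:[1,\infty)\to(0,\infty)$ be continuous and non-decreasing. Suppose that $G$ is analytic at $is$ and $\norm{G(is)}\leq M(|s|)$ for all real $s$ with $|s|\geq1$. Then there are $c,C>0$ such that
\begin{align*}
 \norm{f(t)-f_0(t)}\leq C\sup_{s\geq1}s^{-m}e^{-ct/M(s)},\quad t\geq2.
\end{align*}
If $M$ has positive increase, then $\norm{f(t)-f_0(t)}=O(M\inv(t)^{-m})$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:continue}, Theorem \ref{thm:main} applies with constant multiples of $M$ in the roles of $M$ and $K$. The choice of $\delta_0$ affects only $c$ and $C$.

Suppose that $M$ has positive increase, and put $R=M\inv(t)$ for large $t$. Then $M(R)=t$, so $t/M(s)\geq c'(R/s)^a$ for $s\leq R$ and some $a,c'>0$. Hence the supremum is $O(R^{-m})$.
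\end{proof}

\begin{cor}\label{cor:exp}
The equivalence in Theorem \ref{thm:intro_rate}(iii) holds.
\end{cor}

\begin{proof}
Assume the condition on $G$ and let $0<\delta'<\delta$. Apply Theorem \ref{thm:main} with $M=1/\delta'$ and $K=Cs^m$. Replacing $\Gamma_0$ by the segment between its endpoints shows that $f_0(t)=O(e^{-\delta't})$. So $f(t)=O(e^{-c\delta't})$ for all $c<1$.

Conversely, if $f$ decays as stated, then its Laplace transform $\hat f$ is analytic in $\{\Re z>-\delta\}$ and bounded in each smaller half-plane. The resolvent identity gives
\begin{align*}
 G(z)=(1-z)^m\hat f(z)+\sum_{j=0}^{m-1}(1-z)^j\chi(1-A)^{-j-1}\chi ,
\end{align*}
and the claim follows.
\end{proof}

Under (W), the location of the poles alone yields a rate.

\begin{cor}\label{cor:poles}
Assume in addition (W), and let $\beta\geq0$ and $c>0$. If $G$ has no poles in $\{\Re z>-c|\Im z|^{-\beta},\ |\Im z|\geq1\}$, then
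\begin{align*}
 \norm{f(t)-f_0(t)}=O(t^{-m/(\nu+\beta)}),\quad t\to\infty.
\end{align*}
\end{cor}

\begin{proof}
Lemma \ref{lem:lines}(iii) gives $\norm{G(is)}=O(|s|^{\nu+\beta})$. Apply Corollary \ref{cor:axis}.
\end{proof}

\section{Optimality of the main results}\label{sec:opt}

We first show that Corollary \ref{cor:axis} is sharp for each individual semigroup. For $\chi=1$ this is the lower bound of \cite{BaDu}. Put
\begin{align*}
 q(t)=\sup_{\tau\geq t}\norm{f(\tau)-f_0(\tau)}.
\end{align*}

\begin{thm}\label{thm:converse}
Assume (F), and that $G$ is analytic at $\pm i$. There are $c,C>0$ with the following property. If $|s|\geq2$, $t\geq1$ and $|s|^mq(t)\leq c$, then $G$ is analytic at $is$ and $\norm{G(is)}\leq Ct$.
\end{thm}

\begin{proof}
Let $F=(1-\partial_t)^mf=\chi T(\cdot)\chi$ and $F_0=(1-\partial_t)^mf_0$. Both functions are bounded. Let $w=\eta+is$ with $0<\eta\leq1$. The Laplace transform of $F_0$ at $w$ equals
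\begin{align*}
 \frac1{2\pi i}\int_{\Gamma_0}\frac{G(z)}{w-z}\,dz .
\end{align*}
This follows from Fubini's theorem if $\eta>1/2$, and by analytic continuation otherwise. Since $|s|\geq2$, the integral is bounded uniformly in $w$.

Fix a smooth function $\theta_0$ which vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Put $\theta(\tau)=\theta_0(\tau-t)$. The Laplace transform of $(1-\theta)(F-F_0)$ at $w$ is $O(t)$. Integration by parts shows that the transform of $\theta(F-F_0)$ equals
\begin{align*}
 \int_t^\infty\big[(1+\partial_\tau)^m(\theta(\tau)e^{-w\tau})\big](f(\tau)-f_0(\tau))\,d\tau .
\end{align*}
Its norm is at most $C|s|^mq(t)/\eta$. The three transforms add up to $G(w)$. So, for some $C_1\geq1$,
\begin{align*}
 \eta(1+\norm{G(w)})\leq C_1\big(\eta t+|s|^mq(t)\big).
\end{align*}
Take $c=c_0/(3C_1)$ and $\eta=c/t$. Then the right-hand side is less than $c_0$, so $is$ lies in the disc of Lemma \ref{lem:continue}. That lemma gives $\norm{G(is)}\leq C/\eta\leq Ct$.
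\end{proof}

\begin{cor}\label{cor:equiv}
Assume (F), and that $G$ is analytic at $is$ for all real $s$ with $|s|\geq1$. Then parts (i) and (ii) of Theorem \ref{thm:intro_rate} hold.
\end{cor}

\begin{proof}
The upper bounds for $f-f_0$ are contained in Corollary \ref{cor:axis}. If $q(t)=O(t^{-m/\alpha})$, apply Theorem \ref{thm:converse} with $t$ equal to a large multiple of $|s|^\alpha$. This proves (i).

For (ii), let $t$ be large and let $c,C$ be as in Theorem \ref{thm:converse}. There is $s$ with $2\leq|s|\leq M\inv(Ct)+1$ and $\norm{G(is)}>Ct$. Hence $q(t)>c|s|^{-m}$. Finally, $M\inv(Ct)=O(M\inv(t))$ by positive increase.
\end{proof}

Hypothesis (F) cannot be replaced by Hilbert space structure alone. The following example shows that the rate of \cite{PoVo} is optimal for truncated unitary groups.

\begin{prp}\label{prp:loss}
Let $\alpha>0$ and $m\in\N_1$. There are a unitary group and an orthogonal projection $\chi$ such that $G$ is analytic and bounded on $\{\Re z>-\max\{1,|\Im z|\}^{-\alpha}\}$, while for some $c>0$ and all large $t$
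\begin{align*}
 \norm{f(t)}\geq c(\log t/t)^{m/\alpha}.
\end{align*}
\end{prp}

\begin{proof}
Fix an integer $p>\alpha$, and let $g(u)$ be the multiple of $\exp(-u^{2p})$ with integral $1$. For large $R$ put $\tau_R=2^{-\alpha-1}R^\alpha\log R$ and
\begin{align*}
 \varrho_R(s)=R^{-1/2}g\big(R^{-1/2}(s-R)\big)(1+\cos\tau_Rs).
\end{align*}
The total mass $\mu_R$ of $\varrho_R$ tends to $1$. On $L^2(\R,\varrho_R\,ds)$ let $A_R$ be multiplication by $is$, and let $\chi_R$ be the orthogonal projection onto the constants. The truncated resolvent is $\mu_R\inv h_R(z)\chi_R$, where
\begin{align*}
 h_R(z)=\int_0^\infty e^{-zt}\psi_R(t)\,dt,\qquad\psi_R(t)=\int_\R e^{ist}\varrho_R(s)\,ds.
\end{align*}
We have $\norm{\psi_R}_{L^1}\leq CR^{-1/2}$. By Fourier inversion, $h_R$ continues to $\Re z\leq0$ as
\begin{align*}
 h_R(z)=2\pi\varrho_R(-iz)-\int_{-\infty}^0e^{-zt}\psi_R(t)\,dt .
\end{align*}
Let $z=\xi+is$ with $-\max\{1,|s|\}^{-\alpha}<\xi\leq0$. Then
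\begin{align*}
 |\varrho_R(-iz)|\leq CR^{-1/2}\exp\big(\tau_R|\xi|-\tfrac12R^{-p}(s-R)^{2p}\big).
\end{align*}
If $s\geq R/2$, then $\tau_R|\xi|\leq\frac12\log R$. If $s<R/2$, then the exponent is negative for large $R$, because $p>\alpha$. So $h_R$ is bounded on the required region, uniformly in $R$.

Substituting $s=R+R^{1/2}u$ and using dominated convergence and the Riemann--Lebesgue lemma, we find
\begin{align*}
 (1-iR)^m\int_\R e^{is\tau_R}(1-is)^{-m}\varrho_R(s)\,ds\to\frac12,\quad R\to\infty.
\end{align*}
Take the orthogonal sum over all large rational $R$. Then $\norm{f(\tau_R)}\geq R^{-m}/3$, and $R\asymp(\tau_R/\log\tau_R)^{1/\alpha}$. The numbers $\tau_R$ are dense in a half-line, and $f$ is continuous in norm. This gives the claim.
\end{proof}

Finally, the exponent in Theorem \ref{thm:expansion} cannot be improved under (F) and (W). We use a variant of Zabczyk's example \cite{Za}.

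\begin{ex}
Let $\nu>0$, and let $S_k$ be the nilpotent shift on $\C^{N_k}$, where $N_k=\lceil k^\nu\rceil$. Put $A=\bigoplus_{k\geq2}(ik-1+S_k)$ and $\chi=1$. Then $A$ generates a contraction semigroup and (F) holds. The $k$-th block of $G(1+is)$ has norm $O(1/|s-k|)$, so (W) holds too. All poles lie on $\Re z=-1$. Hence $\Lambda$ is empty for $\delta<1/2$, and $f_0$ decays exponentially.

Apply $e^{t(S_k-1)}$ to $(1,\ldots,1)$. The entries of the result are the probabilities that a Poisson variable with mean $t$ is at most $0,1,\ldots,N_k-1$. By Markov's inequality, $\norm{e^{t(S_k-1)}}\geq1/4$ for $t\leq N_k/4$ and large $k$. Therefore $\norm{f(t)}\geq ck^{-m}$ for these $t$, and so $\norm{f(t)}\geq c't^{-m/\nu}$ for all large $t$.
\end{ex}

\section{Application to waves outside an obstacle}\label{sec:waves}

Let $\obstacle$, $\Omega$ and $\chi$ be as in the introduction. Let $H^1_D(\Omega)$ be the completion of $C_c^\infty(\Omega)$ in the norm $\norm{\nabla u}_{L^2}$. On $\Ho=H^1_D(\Omega)\times L^2(\Omega)$ the operator $\A(u,v)=(v,\Delta u)$, with its natural domain, is skew-adjoint \cite{LaPh}. Elements of $H^1_D(\Omega)$, extended by zero, vanish on a ball inside $\obstacle$. So by Poincar\'e's inequality, multiplication by a function in $C_c^\infty(\R^d)$ maps $\Ho$ boundedly into $H^1_0(\Omega)\times L^2(\Omega)$.

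If $\mathbf x\in D(\A^m)$ is supported in the interior of $\{\chi=1\}$, then
\begin{align*}
 \chi U(t)\mathbf x=f(t)(1-\A)^m\mathbf x .
\end{align*}
Thus $\norm{f(t)}$ bounds the local decay rate $p_m(t)$ of \cite{Bu,St} up to a constant. For the comparison of $\norm{G(z)}$ with $|z|\,\norm{\chi(z^2-\Delta)\inv\chi}$, see \cite[Section 5]{St}.

\begin{prp}\label{prp:waves}
The wave group and $\chi$ satisfy (F), and they satisfy (W) with $\nu=d$. If $\partial\Omega$ is smooth, they satisfy (W) with $\nu=d-1$.
\end{prp}

\begin{proof}
\textit{Step 1: the identity.} Choose $\chi_0\in C_c^\infty(\R^d)$ with $\chi_0=1$ near $\obstacle$ and $\chi=1$ near $\spt\chi_0$. Put $j=1-\chi_0$ and $V(u,v)=(0,[\Delta,j]u)$. Let $U_0$ be the free wave group on $H^1(\R^d)\times L^2(\R^d)$, with generator $\A_0$. For $z\in\C_+$ let $\RR_0(z)$ be the resolvent of $\A_0$, and let $\RR(z)$ be the restriction of $(z-\A)\inv$ to $H^1_0(\Omega)\times L^2(\Omega)$.

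Since $\A j-j\A_0=V$ and $\A_0j-j\A=V$ on the respective domains, we have
\begin{align*}
 \RR(z)j=(j+\RR(z)V)\RR_0(z),\qquad j\RR(w)=\RR_0(w)(j-V\RR(w)).
\end{align*}
Insert $1=(1-j^2)+j^2$ between the two factors in $(w-z)\RR(z)\RR(w)$. As in \cite{Vo}, this yields
\begin{align*}
 \RR(z)-\RR(w)&=(w-z)\RR(z)(1-j^2)\RR(w)\\
 &\quad+(j+\RR(z)V)(\RR_0(z)-\RR_0(w))(j-V\RR(w)).
\end{align*}
Multiply by $\chi$ on both sides, and note that $V=\chi V\chi$ and $1-j^2=\chi(1-j^2)\chi$.

Fix $t_0>\operatorname{diam}\spt\chi$, and an open ball $B$ containing all points within distance $t_0+3$ of $\spt\chi$. Let $X_0=H^1_0(B)\times L^2(B)$ with the energy norm. Let $\tilde\chi\in C_c^\infty(B)$ be equal to $1$ on $\spt\chi$. We have proved (\ref{eq:identity}) with
\begin{align*}
 G_0=\chi\RR_0\chi,\qquad Q=1-j^2,\qquad J=J'=j\tilde\chi,\qquad W=W'=V.
\end{align*}

\textit{Step 2: the free resolvent.} Let $\theta$ be smooth, with $\theta=1$ on $[0,t_0+1]$ and $\theta=0$ on $[t_0+2,\infty)$. Let $\A_B$ be the skew-adjoint generator of the Dirichlet wave group on $B$. By finite speed of propagation,
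\begin{align}\label{eq:split}
 G_0(z)=\chi\,\kappa(z-\A_B)\chi+E(z),
\end{align}
where
\begin{align*}
 \kappa(\zeta)=\int_0^\infty e^{-\zeta t}\theta(t)\,dt,\qquad E(z)=\int_{t_0}^\infty e^{-zt}(1-\theta(t))\chi U_0(t)\chi\,dt.
\end{align*}
The function $\kappa$ is entire. In every vertical strip it satisfies $|\kappa(\zeta)|\leq C(1+|\zeta|)\inv$ and $|\kappa'(\zeta)|\leq C(1+|\zeta|)^{-2}$. By the spectral theorem for $\A_B$ and Fubini's theorem, the first term in (\ref{eq:split}) satisfies the bounds required in (F).

If $d$ is odd, then $E=0$ by Huygens' principle. Let $d$ be even and $t\geq t_0$. The entries of $\chi U_0(t)\chi$ then have the kernels
\begin{align*}
 c_d\,\chi(x)\chi(y)\,\partial_t^l(t^2-|x-y|^2)^{-(d-1)/2},\quad l=0,1,2.
\end{align*}
These are smooth in $x,y$ and holomorphic in $t$ for $\Re t\geq t_0$. They are bounded there, together with each of their derivatives. For $\pm\Im z>0$, rotate the part $t>t_0+3$ of the integral defining $E$ to the ray $t_0+3\mp i[0,\infty)$. This continues $E$ to $\{\Im z\neq0\}$, with compact values. Two integrations by parts and Cauchy's estimate give $\norm{E(z)}+\norm{E'(z)}=O(|z|^{-2})$ on the intersection of $\Sigma$ with any vertical strip. So (F) holds.

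\textit{Step 3: ranks.} Let $\mathcal N_D(\lambda)$ be the number of Dirichlet eigenvalues of a bounded open set $D\subset\R^d$ below $\lambda^2$. We have $\mathcal N_D(\lambda)=O(\lambda^d)$ by comparison with a cube. If $\partial D$ is smooth, then $\mathcal N_D(\lambda)=c_D\lambda^d+O(\lambda^{d-1})$ by the theorem of Seeley and Pham The Lai \cite{Se,Ph}. In that case an interval of fixed length about $\lambda$ contains $O(\lambda^{d-1})$ square roots of eigenvalues.

For $z=\xi+is$, restrict $\kappa(z-\A_B)$ in (\ref{eq:split}) to the spectral subspace of $\A_B$ for $i[s-C/\ep,s+C/\ep]$. The error is at most $\ep$ and the rank is $O(|s|^{d-1})$. Since $E(z)$ is compact and tends to zero as $|s|\to\infty$, this proves (W) for $G_0$.

For $G(1+is)$, cut the Laplace integral at a time $t_1$ so large that the error is at most $\ep/2$. Let $D$ be the intersection of $\Omega$ with a sufficiently large ball, and let $\A_D$ generate the Dirichlet wave group on $D$. By finite speed of propagation, the remaining integral is $\chi\,\kappa_1(1+is-\A_D)\chi$, where $\kappa_1(\zeta)=(1-e^{-\zeta t_1})/\zeta$. Restricting to a spectral interval of fixed length as before, we obtain rank $O(|s|^d)$ in general, and $O(|s|^{d-1})$ if $\partial\Omega$ is smooth.
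\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:intro_rate} and \ref{thm:intro_exp}]
By Proposition \ref{prp:waves} and Lemma \ref{lem:lines}, $G$ is meromorphic on $\Sigma$. As is well known, it has no non-zero poles on the imaginary axis. Such a pole would give a non-trivial outgoing solution of the homogeneous Helmholtz equation with zero Dirichlet data. Rellich's uniqueness theorem and unique continuation in the connected set $\Omega$ exclude this; see \cite[Chapter 4]{DyZw} and \cite[Appendix B]{Bu}.

Theorem \ref{thm:intro_rate} now follows from Corollaries \ref{cor:equiv} and \ref{cor:exp}. Theorem \ref{thm:intro_exp} follows from Theorem \ref{thm:expansion}.
\end{proof}

We close with the resulting relation between resonances and polynomial decay. Let the obstacle be smooth. If there are no resonances in $\{\Re z>-c|\Im z|^{-\beta},\ |\Im z|\geq1\}$, then Corollary \ref{cor:poles} gives
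\begin{align*}
 \norm{f(t)-f_0(t)}=O\big(t^{-m/(d-1+\beta)}\big).
\end{align*}
Conversely, by Theorem \ref{thm:intro_rate}(i) and Lemma \ref{lem:continue}, the rate $t^{-m/\beta}$ forces such a resonance-free region. The case $\beta=0$ of the first statement is the result of \cite{St}. It now follows from a resolvent bound on the imaginary axis alone.

\begin{thebibliography}{99}

\bibitem{BBT} C. Batty, A. Borichev and Y. Tomilov, \emph{$L^p$-tauberian theorems and $L^p$-rates for energy decay}, J. Funct. Anal. 270 (2016).

\bibitem{BaDu} C. Batty and T. Duyckaerts, \emph{Non-uniform stability for bounded semi-groups on Banach spaces}, J. Evol. Equ. 8 (2008).

\bibitem{BoPe} J.-F. Bony and V. Petkov, \emph{Resolvent estimates and local energy decay for hyperbolic equations}, Ann. Univ. Ferrara 52 (2006).

\bibitem{BoTo} A. Borichev and Y. Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. 347 (2010).

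\bibitem{Bu} N. Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. 180 (1998).

\bibitem{BuZw} N. Burq and M. Zworski, \emph{Resonance expansions in semi-classical propagation}, Comm. Math. Phys. 223 (2001).

\bibitem{CST} R. Chill, D. Seifert and Y. Tomilov, \emph{Semi-uniform stability of operator semigroups and energy decay of damped waves}, arXiv:2007.04711.

\bibitem{DaSi} E. B. Davies and B. Simon, \emph{Eigenvalue estimates for non-normal matrices and the zeros of random orthogonal polynomials on the unit circle}, J. Approx. Theory 141 (2006).

\bibitem{De} G. Debruyne, \emph{A general quantified Ingham--Karamata Tauberian theorem}, arXiv:2411.03809.

\bibitem{DeSe} G. Debruyne and D. Seifert, \emph{An abstract approach to optimal decay of functions and operator semigroups}, arXiv:1804.02374.

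\bibitem{DyZw} S. Dyatlov and M. Zworski, \emph{Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.

\bibitem{HeSj} B. Helffer and J. Sj\"ostrand, \emph{From resolvent bounds to semigroup bounds}, Actes du colloque d'\'Evian, 2009.

\bibitem{LSW} D. Lafontaine, E. A. Spence and J. Wunsch, \emph{For most frequencies, strong trapping has a weak effect in frequency-domain scattering}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{LaPh} P. D. Lax and R. S. Phillips, \emph{Scattering theory}, Academic Press, 1967.

\bibitem{Ph} Pham The Lai, \emph{Meilleures estimations asymptotiques des restes de la fonction spectrale et des valeurs propres relatifs au laplacien}, Math. Scand. 48 (1981).

\bibitem{PoVo} G. Popov and G. Vodev, \emph{Distribution of the resonances and local energy decay in the transmission problem}, Asymptot. Anal. 19 (1999).

\bibitem{RSS} J. Rozendaal, D. Seifert and R. Stahn, \emph{Optimal rates of decay for operator semigroups on Hilbert spaces}, Adv. Math. 346 (2019).

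\bibitem{Se} R. Seeley, \emph{An estimate near the boundary for the spectral function of the Laplace operator}, Amer. J. Math. 102 (1980).

\bibitem{St} R. Stahn, \emph{Local decay of $C_0$-semigroups with a possible singularity of logarithmic type at zero}, arXiv preprint, 2017.

\bibitem{Ste} P. Stefanov, \emph{Resonance expansions and Rayleigh waves}, Math. Res. Lett. 8 (2001).

\bibitem{TaZw98} S.-H. Tang and M. Zworski, \emph{From quasimodes to resonances}, Math. Res. Lett. 5 (1998).

\bibitem{TaZw00} S.-H. Tang and M. Zworski, \emph{Resonance expansions of scattered waves}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{Vo} G. Vodev, \emph{Semi-classical resolvent estimates and regions free of resonances}, Math. Nachr. 287 (2014).

\bibitem{Za} J. Zabczyk, \emph{A note on $C_0$-semigroups}, Bull. Acad. Polon. Sci. 23 (1975).

\end{thebibliography}

\end{document}
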